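\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}}

\begin{document}

\title[The singular set of planar optimal maps]{Sharp dimension bounds for the singular set of planar optimal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the Hausdorff dimension of the singular set of an optimal transport map onto a planar Lipschitz domain can be. The best bound is $1$ for H\"older densities, and $5/4$ for densities that are only bounded away from zero and infinity.
\end{abstract}

\maketitle

G. De Philippis and A. Figalli \cite{DF} asked for an estimate of the size of the singular set of an optimal transport map. We answer this question in the plane, for targets with non-smooth boundary.

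\begin{theorem}
Let $f,g$ be probability densities on bounded open sets $\Omega,\Lambda\subset\R^2$, bounded away from zero and infinity there. Let $\Sigma\subset\Omega$ be the singular set of the optimal map from $f$ to $g$ for the quadratic cost.
\begin{itemize}
\item[(i)] If $\Lambda$ is a Lipschitz domain and $f,g$ are H\"older continuous, then $\dim_H\Sigma\le1$.
\item[(ii)] With no further assumption,
\[
\dim_H\Sigma\le 1+\tfrac14(\dim_P\partial\Lambda)^2 .
\]
In particular, $\dim_H\Sigma\le5/4$ if $\Lambda$ is a Lipschitz domain.
\item[(iii)] For every $s\in[1,2)$ and $\eps>0$ there is an example with $\Omega$ a square, $f$ constant, $\dim_P\partial\Lambda\le s$ and $\dim_H\Sigma>1+s^2/4-\eps$. For $s=1$ the set $\Lambda$ can be taken to be a Lipschitz domain.
\end{itemize}
\end{theorem}

Here $\dim_H$ and $\dim_P$ are the Hausdorff and packing dimensions; we refer to \cite{Ma} for these notions and for Frostman's lemma. By Y. Brenier's theorem \cite{B}, the optimal map is the gradient of a convex Lipschitz function $u:\R^2\to\R$ with $(\nabla u)_\#(f\,dx)=g\,dy$. Its {\em singular set} is
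\[
\Sigma:=\{x\in\Omega:\partial u(x)\cap\Lambda=\emptyset\}.
\]
A. Figalli \cite{F} and A. Figalli and Y.-H. Kim \cite{FK} proved that $\Sigma$ is relatively closed and Lebesgue negligible, and that $\nabla u$ is locally H\"older continuous on $\Omega\setminus\Sigma$. The points where a convex function on $\R^2$ is not differentiable form a set of dimension at most $1$, see \cite{Z}. The problem is therefore to estimate the rest of $\Sigma$, namely
\[
E:=\{x\in\Omega:u\text{ is differentiable at }x\text{ and }\nabla u(x)\in\partial\Lambda\}.
\]

L. Caffarelli \cite{C} showed that there are no singularities when $\Lambda$ is convex. For non-convex $\Lambda$ the set $\Sigma$ can have dimension $1$ even if all data are smooth (see \cite{C,CLLLW}), so (i) is optimal as well. Polygonal targets are treated in \cite{CLL,MR}. The closest result to ours is due to S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu \cite{CLLLW}, who recently proved that $\dim_H\Sigma\le n-1$ for $C^\infty$ domains and densities in $\R^n$. Their proof replaces $\partial\Lambda$ by Taylor polynomials of arbitrarily high degree, and so it does not apply to Lipschitz boundaries.

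Our arguments are two-dimensional. They take place on the graph $\Gamma:=\{(x,y):y\in\partial u(x)\}$, which is a Lipschitz surface because $(x,y)\mapsto x+y$ is bi-Lipschitz on it. The upper bounds start from the lemma below. It says that, if a measure on $\Gamma$ loses dimension when projected to the target, then its typical points lie in the middle of long segments along which $u$ is almost affine. We write $\pi(x,y):=x$, and $B$ is a closed disc whose concentric double is contained in $\Omega$.

\begin{lemma}
Let $F\subset\R^2$ be a compact set that can be covered by $Ch^{-s}$ discs of radius $h$ for every $h\le1$. Let $\mu$ be a finite measure on $\Gamma\cap(B\times F)$ giving mass at most $Cr^D$ to every ball of radius $r$, and let $0<\kappa<\min\{1,D-s\}$. Then, for $\mu$-a.e. $\gamma=(x,y)$ and all sufficiently small dyadic $h$, the following hold with $\ell:=h^{1-\kappa}$:
\begin{itemize}
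\item[(a)] there are $(x^\pm,y^\pm)\in\Gamma$ with $|y^\pm-y|\le h$, $|x^\pm-x|\ge\ell$ and $\dist(x,[x^-,x^+])\le Ch$;
\item[(b)] $\pi(\Gamma\cap B_{c\ell}(\gamma))$ can be covered by $C\ell/h$ discs of radius $h$;
\item[(c)] $\pi(\Gamma\cap(B\times\overline B_h(y)))$ lies within distance $Ch$ of a line through $x$.
\end{itemize}
\end{lemma}

The Lemma is proved at the end of the paper. We shall use two known consequences of the inequality $|\{x\in\Omega:\nabla u(x)\in A\}|\le C|A|$, valid for all Borel sets $A$. First, $u$ is strictly convex in $\Omega$; this is a classical theorem of Alexandrov on the planar inequality $\det D^2u\ge c$, see \cite[Lemma 2.3 and Remark 2.4]{Mo}. Second, if $\Delta\subset\Omega$ is a triangle and $L$ is affine, then
\begin{equation}\label{tri}
0\le u-L\le t\ \text{ on }\Delta\qquad\Longrightarrow\qquad|\Delta|\le C_0t,
\end{equation}
compare \cite[Lemma 2.2]{Mo}. Indeed, after an area preserving linear change of variables $\Delta$ is equilateral. On the concentric triangle of half the size we then have $|\nabla(u-L)|\le Ct|\Delta|^{-1/2}$, whence $|\Delta|\le Ct^2/|\Delta|$.

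We begin with part (ii), whose proof is the shortest.

\begin{proof}[Proof of {\rm(ii)}]
Suppose that $s>\dim_P\partial\Lambda$ and $\dim_HE>d>1+s^2/4$; note that $d>s$. The set $\partial\Lambda$ is a countable union of compact sets of upper Minkowski dimension less than $s$. By Frostman's lemma there are one such set $F$, a disc $B$ and a probability measure $\mu$ on $\Gamma\cap(B\times F)$ such that
\begin{equation}\label{frost}
\pi_\#\mu(B_r(x))\le Cr^d\qquad\text{for all }x\in\R^2,\ r>0 .
\end{equation}
Let $D$ be the supremum of the exponents $t$ for which some non-zero restriction of $\mu$ gives mass $O(r^t)$ to balls of radius $r$. Since $\Gamma$ is two-dimensional, $d\le D\le2$.

Let $0<\kappa<\min\{1,D-s\}$ and apply the Lemma to a restriction of $\mu$ with exponent larger than $s+\kappa$. By (b) and \eqref{frost}, for $\gamma$ in a set of positive measure we have
\[
\mu(B_{c\ell}(\gamma))\le C\ell h^{d-1}=C\ell^{\,1+(d-1)/(1-\kappa)}
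\]
for all small dyadic $h$. Hence $D\ge1+(d-1)/(1-\kappa)$. Letting $\kappa$ increase, we find that $D-s<1$ and
\[
d-1\le(D-1)\big(s-(D-1)\big)\le s^2/4,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
Suppose that $\dim_HE>d>1$. Let $K\subset E$ be compact, contained in the interior of a disc $B$, and let $\mu$ be a non-zero measure on $\Gamma\cap\pi^{-1}(K)$ satisfying \eqref{frost}. Since $\nabla u$ is continuous on $K$, we identify $\mu$ with $\pi_\#\mu$. We shall replace $K$ several times by a compact subset of positive measure. In particular, we assume that $\nabla u(K)$ lies in a single chart, in which $\Lambda$ is the supergraph of a Lipschitz function with respect to every direction $e$ in an open arc.

The Lemma shows that $u$ is flatter than quadratic at typical points. We shall contradict this by a Harnack inequality for the partial Legendre transform of $u$.

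\step{Step 1: typical points.}
Whenever a point $x\in K$ is fixed, we translate and subtract an affine function so that $x=0$, $u(0)=0$ and $\nabla u(0)=0$. For $\mu$-a.e. $x$ we have
\begin{equation}\label{growth}
|y'|\le C|x'|^{d-1},\qquad u(x')\ge c|x'|^{d/(d-1)}\qquad\text{for }(x',y')\in\Gamma,\ |x'|\text{ small};
\end{equation}
similar bounds are used in \cite{CLLLW}. Indeed, by differentiation of measures $\Delta u(B_r)\le C\mu(B_r)\le Cr^d$ for small $r$. As $u$ is convex and non-negative, this gives $u\le Cr^d$ on $B_r$, and hence the first inequality. The second follows from \eqref{tri}, applied to the triangle with vertices $0,x',x''$, where $x''\perp x'$ and $|x''|=c|x'|^{1/(d-1)}$ with $c$ small.

The directions $e$ which are within angle $h^{\eps/2}$ of being orthogonal to the line in (c) have measure $O(h^{\eps/2})$. By the Borel--Cantelli lemma and Fubini's theorem we can thus choose $e$ in our arc, and coordinates with $e=(0,1)$, such that for $\mu$-a.e. $x$, every $\eps>0$ and all small $h$
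\begin{equation}\label{transv}
(x',y')\in\Gamma,\quad|y'|\le h\qquad\Longrightarrow\qquad|x'|\le h^{-\eps}(h+|x_2'|).
\end{equation}
In the chart, $\Lambda=\{y_2>\rho(y_1)\}$. Let $v$ be the Legendre transform of $u$. By strict convexity of $u$, the function $v$ is $C^1$ near $\nabla u(K)$. Set
\[
\phi(p,q):=\min_{x_1}\,\big(u(x_1,q)-px_1\big)=\max_{y_2}\,\big(qy_2-v(p,y_2)\big).
\]
After shrinking $K$, the points $(\partial_1u(x),x_2)$ with $x\in K$ lie in the interior of a small rectangle $P\times Q$. On it the minimum is attained at a unique $x_1=X(p,q)=-\partial_p\phi(p,q)$, which depends continuously on $(p,q)$. Moreover, since $u$ is differentiable on $K$, we may assume that all $(x,y)\in\Gamma$ with $(y_1,x_2)\in P\times Q$ have $x\in B$ and $y$ in the chart.

Put $\Theta(y):=g(y)/f(\nabla v(y))$. For $p\in P$, let $\nu_p$ and $\sigma_p$ be the restrictions to $Q$ of the images of $dy_2$ and of $(\Theta1_\Lambda)(p,y_2)\,dy_2$ under the monotone map $y_2\mapsto\partial_2v(p,y_2)$. These measures have bounded mass, and $\nu_p=\partial_q^2\phi(p,\cdot)$. The measure $\partial_pX$ is the image of $dx$ under $x\mapsto(\partial_1u(x),x_2)$, so the transport condition reads $\partial_pX=\sigma_p\,dp$. Therefore, for $\chi\in C^2_c(Q)$,
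\begin{equation}\label{eq}
\frac d{dp}\int\chi X\,dq=\int\chi\,d\sigma_p,\qquad\frac{d^2}{dp^2}\int\chi\,d\nu_p=-\int\chi''\,d\sigma_p .
\end{equation}
Let $k(p):=\partial_2v(p,\rho(p))$. Then $\sigma_p$ vanishes on $\{q<k(p)\}$, while all the points $(p,y_2)$ that are mapped to $\{q>k(p)\}$ belong to $\Lambda$.

For a fixed $x\in K$, normalized as above, define
\[
N(\ell):=\nu_0([-\ell,\ell]).
\]
We claim that there is $\beta_0=\beta_0(d)>1$ such that, for $\mu$-a.e. $x$ and all small $\ell$,
\begin{equation}\label{N}
c\,\ell^{1/(d-1)}\le N(\ell)\le\ell^{\beta_0}.
\end{equation}
The lower bound follows from \eqref{growth} and $\phi(0,\ell)\le\ell N(\ell)$. For the upper bound use (a) with $s=1$ and $\kappa=(d-1)/2$, together with \eqref{transv} for $\eps=\kappa/4$. We get $|x_2^\pm|\ge\frac12h^{1-3\kappa/4}$ and $|x^\pm|\le2h^{-\kappa/4}|x_2^\pm|$. The numbers $x_2^\pm$ have opposite signs, because $[x^-,x^+]$ passes within $Ch$ of the origin. Since
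\[
0\le\phi(0,x_2^\pm)\le u(x^\pm)\le h|x^\pm|\le2h^{1-\kappa/4}|x_2^\pm|,
\]
convexity gives $N(\frac14h^{1-3\kappa/4})\le Ch^{1-\kappa/4}$, which proves the claim.

We now fix a small $\eps>0$, depending only on $d$ and on the H\"older exponent of $f$ and $g$. We shrink $K$ so that \eqref{growth}, \eqref{transv} and \eqref{N} hold on $K$ with uniform constants and thresholds. From now on $\ell$ is a small dyadic number and
\[
R:=\ell^{-\eps},\qquad\tau:=\ell^{(d-1)/2},\qquad\eta:=\ell^{(d-1)/4}.
\]
As $N(3R\ell)\le3R\ell$, \eqref{transv} gives
\begin{equation}\label{column}
|(X(0,q),q)|\le\ell^{1-3\eps}\qquad\text{for }|q|\le3R\ell .
\end{equation}

\step{Step 2: choice of a window.}
Given $x\in K$, choose a closed interval $J\supset[x_2-R\ell,x_2+R\ell]$ of length $3R\ell$ whose endpoints, before normalization, are multiples of $R\ell$. Let
\[
a:=1_{\{k\le\max J\}},\qquad T:=k^{-1}(J).
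\]
Notice that $\sigma_p\le Ca(p)\nu_p$ on $J$. For $W=(-\tau_-,\tau_+)$ with $\tau_\pm\in[\ell,\tau]$, let $G(p,p')$ be the Dirichlet Green function of $-d^2/dp^2$ on $W$, and put
\[
G(p):=G(p,p)=\frac{(p+\tau_-)(\tau_+-p)}{\tau_-+\tau_+},\qquad\omega(p):=\frac{G(p)}{G(0,p)}=1+\frac{|p|}{\tau_\mp}\quad\text{for }\pm p\ge0 .
\]

Assume first that $\int_WGa\le2\ell^2$. Let $\chi(q):=(1-(q/R\ell)^2)_+^3$, which satisfies $\chi''\ge-C(R\ell)^{-2}\chi$, and let $m(p):=\int\chi\,d\nu_p$. By \eqref{eq}, $m''\le C(R\ell)^{-2}am$. We apply Green's formula on $(-\tau_-,p)$ if $p>0$, and on $(p,\tau_+)$ if $p<0$. Since $m\ge0$, we obtain
\[
m(0)\ge\frac{m(p)}{\omega(p)}-\frac C{(R\ell)^2}\int_WG(0,\cdot)\,am\ge\frac{m(p)}{\omega(p)}-\frac C{R^2}\sup_W\frac m\omega .
\]
Hence $m\le2\omega\,m(0)\le2\omega N(R\ell)$, and in particular
\begin{equation}\label{mass}
\nu_p([-R\ell/2,R\ell/2])\le C\omega(p)N(R\ell)\qquad\text{for }p\in W .
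\end{equation}
By \eqref{eq} and \eqref{N}, the derivative of $p\mapsto\int\chi X\,dq/\int\chi\,dq$ lies between $0$ and $Ca\omega$. On $\frac12W$ we have $G(0,p)\ge\ell/4$, that is, $\omega\le4G/\ell$. Integrating, we find that
\begin{equation}\label{close}
\text{for every $p\in\tfrac12\overline W$ there is $|q|\le R\ell$ such that $|X(p,q)-X(0,q)|\le C\ell$.}
\end{equation}
Together with \eqref{column} and \eqref{growth}, this gives $\tau_\pm\le C\ell^{(1-3\eps)(d-1)}<\tau$.

Now let $I_-:=\int_{-\tau_-}^0Ga$ and $I_+:=\int_0^{\tau_+}Ga$, regarded as continuous functions of $(\tau_-,\tau_+)\in[\ell,\tau]^2$. The three functions
\[
\ell^2-I_-,\qquad\ell^2-I_+,\qquad I_-+I_+-2\ell^2
\]
are positive, respectively, on the boundary arcs $\{\tau_-=\ell\}$, $\{\tau_+=\ell\}$ and $\{\max\tau_\pm=\tau\}$. For the first two this follows from $G\le\dist(\cdot,\partial W)$, and for the third we have just proved it. If the three sets where they are positive covered the square, they would have a common point by Sperner's lemma. This is impossible, since the functions sum to zero. We can therefore fix a window $W=W(x,\ell)$ such that
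\begin{equation}\label{balance}
\int_{-\tau_-}^0Ga=\int_0^{\tau_+}Ga=\ell^2 .
\end{equation}
It satisfies \eqref{mass} and \eqref{close}.

\step{Step 3: the set $T$ is negligible.}
We claim that, for $\mu$-a.e. $x$ and all small $\ell$,
\begin{equation}\label{tips}
\int_{W\cap T}G\le\eta\ell^2 .
\end{equation}
In this step we work in the original coordinates. Decompose $W$ into dyadic Whitney intervals $I$. There are boundedly many of each length, and $G$ is comparable to $|I|$ on $I$. If \eqref{tips} fails, one of them satisfies
\begin{equation}\label{pair}
|I|\ge c\sqrt\eta\,\ell,\qquad|I\cap k^{-1}(J)|\ge\frac{c\,\eta\ell^2}{|I||\log\ell|},\qquad|I\cap\{k\le\max J\}|\le\frac{C\ell^2}{|I|}.
\end{equation}
The intervals $J$ have bounded overlap. Applying the third inequality to the highest admissible $J$, we see that for each $I$ at most $C|\log\ell|/\eta$ intervals $J$ satisfy \eqref{pair}. So there are at most $C|\log\ell|\,\eta^{-3/2}\ell^{-1}$ pairs $(I,J)$.

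Fix a pair and let $p_I$ be the center of $I$. We divide the points $x$ that give rise to this pair into $O(|\log\ell|)$ classes, according to the value of $p=\partial_1u(x)$. One class is defined by $|p-p_I|\le\ell/4$, and the others by the sign and the dyadic size of $p-p_I$. Recall that $p_I$ belongs to all the windows involved and that $\tau_\pm\ge\ell$. Hence, given two points of the same class, the value of $p$ for one of them lies in the half window $\frac12\overline W$ of the other. By \eqref{close}, and by \eqref{column} at both points, each class has diameter at most $C\ell^{1-3\eps}$. By \eqref{frost}, the set where \eqref{tips} fails has outer measure at most
\[
C|\log\ell|^2\,\eta^{-3/2}\ell^{(1-3\eps)d-1}=C|\log\ell|^2\,\ell^{\frac58(d-1)-3\eps d}.
\]
This is summable over dyadic $\ell$, and the claim follows. We fix a point $x\in K$ for which it holds.

\step{Step 4: a Harnack inequality.}
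If $(x',y')\in\Gamma$, $y_1'\in W$ and $|x_2'|\le R\ell$, then $u(x')\le x'\cdot y'\le C\tau$. By \eqref{growth}, both $|x'|$ and $|y'|$ are bounded by a positive power of $\ell$. Let $\Theta_0>0$ be the value at the origin of the continuous extension of $\Theta$. The H\"older continuity of $f$ and $g$ gives
\begin{equation}\label{freeze}
|\sigma_p-\Theta_0a(p)\nu_p|\le C\big(\ell^{\alpha}a(p)+1_T(p)\big)\nu_p\quad\text{on }[-R\ell,R\ell],\ \text{for }p\in W,
\end{equation}
where $\alpha\in(0,(d-1)/4]$ does not depend on $\eps$. We shall deduce that, for $\ell^2\le r\le r_0:=\ell/R$,
\begin{equation}\label{harnack}
N(r)\ge cR^{-3/2}\,\frac r\ell\,N\Big(\frac\ell{2R}\Big)-C\Big(\frac\ell r\Big)^2\ell^\alpha N(R\ell).
\end{equation}
Below, $O(\ell^\infty)$ denotes quantities that decay faster than any power of $\ell$. By \eqref{N} they can be absorbed in the last term of \eqref{harnack}.

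Let $p_t$ be a Brownian motion with generator $d^2/dp^2$ starting at $0$, let $\zeta$ be its exit time from $W$, and let $A_t:=\Theta_0\int_0^ta(p_{t'})\,dt'$. From any starting point, the expectation of $A_\zeta$ is at most $\Theta_0\int_WGa=2\Theta_0\ell^2$. By the Markov property this implies $\mathbb E\exp(cA_\zeta/\ell^2)\le2$ (Khas'minskii's lemma \cite{Kh}). In particular, $\mathbb P(A_\zeta>R\ell^2)=O(\ell^\infty)$.

The events $\mathcal E_\pm:=\{p_\zeta=\pm\tau_\pm\}$ have probabilities $\pi_\pm\ge\ell$. From a starting point $p$ with $\pm p>0$, the probability of $\mathcal E_\pm$ is $\pi_\pm\omega(p)$. Thus \eqref{balance} gives $\mathbb E[A_\zeta;\mathcal E_\pm]\ge\Theta_0\pi_\pm\ell^2$, and consequently
\begin{equation}\label{clock}
\mathbb P\big(\mathcal E_\pm\cap\{\tfrac12\Theta_0\ell^2\le A_\zeta\le R\ell^2\}\big)\ge c\,\pi_\pm/R .
\end{equation}

Fix a smooth function $\theta$ with $1_{[-1/2,1/2]}\le\theta\le1_{[-1,1]}$, and let $\theta^r_t$ be the solution of $\partial_t\theta^r_t=\partial_q^2\theta^r_t$ with initial value $\theta(\cdot/r)$. Fix a cutoff $0\le\psi\in C_c^\infty(Q)$ equal to $1$ near the origin, and set $M(p,t):=\int\psi\theta^r_t\,d\nu_p$. By \eqref{eq}, \eqref{mass} and \eqref{freeze},
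\[
|\partial_p^2M+\Theta_0a\,\partial_tM|\le Cr^{-2}(\ell^\alpha a+1_T)\,\omega N(R\ell)+Cr^{-2}e^{-c(R\ell)^2/t},
\]
where the last term accounts for the region $|q|>R\ell/2$. The function $M$ and its $t$-derivatives are $C^{1,1}$ in $p$, so It\^o's formula applies to $M(p_t,A_t)$, as one sees by mollifying in $p$. The occupation density of $p_t$ up to time $\zeta$ has mean $G(0,\cdot)=G/\omega$. Using \eqref{balance} and \eqref{tips} we obtain
\begin{equation}\label{rep}
\Big|\int\theta(q/r)\,d\nu_0-\sum_\pm\int\psi\,U_r^\pm\,d\nu_{\pm\tau_\pm}\Big|\le C\Big(\frac\ell r\Big)^2\ell^\alpha N(R\ell)+O(\ell^\infty),
\end{equation}
where $U_r^\pm(q):=\mathbb E[\theta^r_{A_\zeta}(q);\mathcal E_\pm]$. We claim that
\begin{equation}\label{kernel}
U_r^\pm\ge cR^{-3/2}(r/\ell)\,U_{r_0}^\pm-O(\ell^\infty)\qquad\text{on }\R .
\end{equation}
For $|q|\le\ell$ we have $U^\pm_{r_0}(q)\le\pi_\pm$, while \eqref{clock} gives $U_r^\pm(q)\ge c\,\pi_\pm R^{-3/2}r/\ell$. Let $|q|>\ell$. If $t\ge q^2/R$, the heat kernel at time $t$ varies by a bounded factor on $[q-r_0,q+r_0]$, so that $\theta^r_t(q)\ge c(r/r_0)\theta^{r_0}_t(q)$. If $t<q^2/R$, then $\theta_t^{r_0}(q)\le2e^{-cR}$. This proves \eqref{kernel}. Combining it with \eqref{rep} for $r$ and for $r_0$, we get \eqref{harnack}.

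\step{Step 5: conclusion.}
Let $H(L):=-\log_2N(2^{-L})$, a non-decreasing function. By \eqref{N},
\[
\beta:=\limsup_{L\to\infty}H(L)/L\in[\beta_0,1/(d-1)].
\]
Put $\delta:=\alpha/5$ and take a large $L'$ with $H(L')\ge(\beta-\eps)L'$. There are at least $c\delta/\eps$ integers $L\in[(1-\delta)L',(1-\delta/2)L']$ for which the intervals $[(1-\eps)L,(1+2\eps)L]$ are pairwise disjoint. As $\eps$ is small, one of them satisfies
\[
H((1+2\eps)L)-H((1-\eps)L)\le\delta L .
\]
Apply \eqref{harnack} with $\ell=2^{-L}$ and $r=2^{-L'}$. The ratio of the second term on the right to the first is at most $CR^{3/2}(\ell/r)^3\ell^{4\delta}$. This tends to zero, because $\ell/r\le\ell^{-\delta/(1-\delta)}$ and $\delta\le1/20$. Hence
\[
(\beta-\eps)L'\le H(L')\le L'-L+2\eps L+H((1+2\eps)L)\le L'-L+\beta L+C(d)\,\eps L .
\]
It follows that $(\beta_0-1)\delta/2\le C(d)\,\eps$, which is false for small $\eps$.
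\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
We construct the partial Legendre transform of $u$ on the square $S:=[-1,1]^2$, whose points are denoted by $z=(p,q)$. For uniform densities, this way of producing optimal maps is developed in \cite{RS}.

\step{Step 1: from $\phi$ to $u$.}
Let $\phi\in C(S)$ be convex in $q$, concave and uniformly $C^{1,1}$ in $p$, and equal to $(q^2-p^2)/2$ near $\{p=\pm1\}$. Let $\mathcal D$ be an open subset of the interior of $S$ on which $\phi$ is locally $C^{1,1}$ with bounded gradient. Assume that
\begin{equation}\label{recipe}
\partial_p^2\phi=0\ \text{ a.e. outside }\mathcal D,\qquad cw\le-\partial_p^2\phi,\ \partial_q^2\phi\le Cw\ \text{ a.e. in }\mathcal D,
\end{equation}
where the weight $w$ is locally bounded away from zero in $\mathcal D$. The maps
\[
\mathsf X(z):=(-\partial_p\phi(z),q),\qquad\mathsf Y(z):=(p,\partial_q\phi(z))
\]
are injective and locally Lipschitz on $\mathcal D$, and their Jacobians are comparable. The set $\mathsf X(\mathcal D)$ has full measure in $\Omega:=(-1,1)^2$, and $\Lambda:=\mathsf Y(\mathcal D)$ is open. The convex function
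\[
u(x):=\max_{|p|\le1}\,\big(px_1+\phi(p,x_2)\big)
\]
satisfies $\mathsf Y(z)\in\partial u(\mathsf X(z))$ for $z\in\mathcal D$. So $\nabla u$ is the optimal map from the uniform density on $\Omega$ to a density on $\Lambda$ that is bounded away from zero and infinity.

Call {\em hole} a non-trivial horizontal segment on which $\phi$ is affine. The map $\mathsf X$ is continuous on $S$ and sends each hole to a point where $u$ is not differentiable. Therefore $\mathsf X(Z)\subset\Sigma$ for every set $Z$ of interior points of $S$ that are limits of holes.

\step{Step 2: a self-similar function.}
Let $m:=2/s\in(1,2]$, let $M$ be a large integer, and put
\[
b:=16M,\qquad c_i:=\frac{2i-1-M}{4M}\quad(i=1,\dots,M).
\]
The intervals $c_i+b^{-1}[-1,1]$ are contained in $(-1/4,1/4)$ and separated by gaps of length $6/b$. Iterating the maps $t\mapsto c_i+t/b$ we obtain the intervals of generation $n$, of length $2b^{-n}$, and a Cantor set $\mathcal C$. A square of generation $n$ is a product of two such intervals.

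Fix a cutoff $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1/2,1/2]$. Fix $\vartheta_0\in C_c^\infty(-2,2)$ such that $\vartheta_0''\ge-1$, with equality on $[-1,1]$, and set
\[
\vartheta(t):=(1-b^{1-m})\sum_ib^{-2}\vartheta_0(b(t-c_i)),\qquad\Phi(p,q):=\chi(p)\vartheta(q)-\chi(q)\vartheta(p).
\]
Given a non-empty compact set $Z\subset\mathcal C\times\mathcal C$, define
\[
\phi_0(z):=\frac{q^2-p^2}2+\sum_{n\ge0}\sum_Qb^{-(m+1)n}\,\Phi(b^n(z-z_Q)),
\]
where $Q$ runs over the squares of generation $n$ that meet $Z$, and $z_Q=(p_Q,q_Q)$ is the center of $Q$. The series converges in $C^2$. On such a square $Q$, the terms of generation less than $n$ and the initial quadratic add up to a polynomial with Hessian $b^{(1-m)n}\operatorname{diag}(-1,1)$.

For $z\notin Z$, let $n(z)$ be the largest generation of a square that meets $Z$ and contains $z$, and let $w(z):=b^{(1-m)n(z)}$. We have $|\vartheta|\le Cb^{-2}$ and $\vartheta''\ge b^{1-m}-1$, and $\chi''$ vanishes on the support of $\vartheta$. Hence, for large $M$,
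\begin{equation}\label{base}
|D^2\phi_0|\le Cw,\qquad-\partial_p^2\phi_0\ge b^{1-m}w,\qquad\partial_q^2\phi_0\ge b^{1-m}w .
\end{equation}
From now on constants may depend on $M$, unless they are called absolute. If $p,p'\in\mathcal C$ are first separated at generation $n$, between them there is a gap of length at least $b^{-n}$ over which $-\partial_p^2\phi_0\ge b^{(1-m)n}$. So the Lipschitz map $\mathsf X_0:=(-\partial_p\phi_0,q)$ satisfies
\begin{equation}\label{sep}
|\mathsf X_0(z)-\mathsf X_0(z')|\ge c\big(|p-p'|^m+|q-q'|\big)\qquad\text{for }z,z'\in Z .
\end{equation}

Holes will be created with the following profile. For $0<a<1$, let $V(\cdot\,;a)$ be the even $C^{1,1}$ function that vanishes for $|\xi|\ge1$ and satisfies
\[
1+V''=0\ \text{ for }|\xi|<a,\qquad1+V''=\frac1{1-a}\ \text{ for }a<|\xi|<1 .
\]

\step{Step 3: the example for general $s$.}
Let $\mathcal C'\subset\mathcal C$ be the Cantor set that uses only $M':=\lfloor M^{s/2}\rfloor$ of the digits, and take $Z:=\mathcal C'\times\mathcal C$. For a small $\delta>0$, let $r(q):=\delta(1-q^2)$. Define $\Psi(p,q):=r(q)^2V(p/r(q);1/2)$ for $|q|<1$, and $\Psi:=0$ elsewhere. Then $\Psi$ is $C^{1,1}$ with compact support, and $|\partial_q^2\Psi|\le1/2$. Moreover $1+\partial_p^2\Psi$ vanishes on the lens $\{|p|\le r(q)/2\}$, and it equals $1$ or $2$ outside.

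Near the boundary of each square $Q$ that meets $Z$, and inside $Q$, we have $D^2\phi_0=w\operatorname{diag}(-1,1)$. In this region we subtract from $\phi_0$ one copy $w\lambda^2\Psi((z-z_0)/\lambda)$, with $\lambda$ small. The resulting function $\phi\in C^{1,1}(S)$ is as in Step 1, where $\mathcal D$ is the interior of $S$ minus $Z$ and the lenses. The holes accumulate at every point of $Z$, and $\nabla\phi=\nabla\phi_0$ on $Z$.

The set $\partial\Lambda$ is contained in the union of $\mathsf Y(Z)$ and countably many Lipschitz curves. On each of the $(MM')^n$ squares of generation $n$ that meet $Z$, the function $\partial_q\phi_0$ oscillates by at most $Cb^{-mn}$. Thus $\mathsf Y(Z)$ is covered by
\[
C(MM')^n(M')^{(m-1)n}\le Cb^{2n}
\]
discs of radius $b^{-mn}$, and $\dim_P\partial\Lambda\le2/m=s$. On the other hand, \eqref{sep} and the natural measure on $Z$ give
\[
\dim_H\Sigma\ge\dim_H\mathsf X_0(Z)\ge\frac{\log M}{\log b}+\frac{\log M'}{m\log b}\longrightarrow1+\frac{s^2}4\qquad\text{as }M\to\infty .
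\]

\step{Step 4: the Lipschitz example.}
Now $m=2$, and the holes have to fill a subgraph. For $l=(i,i')\in\{1,\dots,M\}^2$, put
\[
\xi_l:=c_i+c_{i'}/b,\qquad t_l:=c_{i'}-1/b,\qquad S_l:=[\xi_l-b^{-2},\xi_l+b^{-2}]\times[t_l,t_l+2/b].
\]
Fix a large $n_0$, depending on $M$, and an interval $I_0$ of generation $n_0$. The {\em cell} of level $0$ is $I_0\times[-1,1]$. On each cell we use the coordinates $(\xi,t)\in S$ obtained by translating and rescaling $p$ and $q$. The copies of the rectangles $S_l$ in a cell of level $j$ are its {\em children}, and they are the cells of level $j+1$. A cell of level $j$ is then the product of an interval of generation $n=n_0+2j$ and one of generation $j$. Distinct cells of the same level have disjoint projections on the $p$-axis. Let $Z$ be the set of points that belong to cells of all levels.

We first define a function $W(\xi,t)$ on the {\em blocks}
\[
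[-1,1]\times[-1,-3/8]\qquad\text{and}\qquad[\xi_l-b^{-2},\xi_l+b^{-2}]\times[-3/8,t_l].
\]
Choose closed intervals $H_l(t)$, for $-3/4\le t\le t_l$, whose endpoints are smooth and move inwards with non-zero speed, such that:
\begin{itemize}
\item the intervals $H_l(-3/4)$ tile $[-1/4,1/4]$;
\item for $t\le-3/8$, the family is symmetric under $\xi\mapsto-\xi$;
\item for $t\ge-1/2$, $H_l(t)=\xi_l+b^{-2}[-a_l(t),a_l(t)]$, where $a_l<1$, $a_l(t_l)=1/2$ and $a_l'(t_l)=-b$.
\end{itemize}
For $t\in[-3/4,-3/8]$, let $W^0(\cdot,t)$ be the even $C^{1,1}$ function, vanishing for $|\xi|\ge1$, such that $1+\partial_\xi^2W^0$ equals $0$ on the $H_l(t)$, equals $1$ on the gaps between them, and equals a constant $\varkappa(t)$ on the two remaining components of $[-1,1]$. This constant is determined by the condition $\int\partial_\xi^2W^0\,d\xi=0$. It is positive, $\varkappa(-3/4)=4/3$ and $\varkappa'<0$. For $t\ge-1/2$ let
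\[
W^1(\xi,t):=\sum_lb^{-4}V\big(b^2(\xi-\xi_l);a_l(t)\big).
\]
For $t\ge-3/4$ we set $W:=(1-\psi(t))W^0+\psi(t)W^1$, where $\psi$ is smooth and non-decreasing, vanishes for $t\le-1/2$ and equals $1$ for $t\ge-3/8$. For $t\in[-1,-3/4]$ we set $W:=V(\xi;a(t))$, where $a$ is smooth and
\[
a'<0,\quad a(-1)=\tfrac12,\quad a'(-1)=-1,\quad a(-\tfrac34)=\tfrac14,\quad\Big(\frac1{1-a}\Big)'(-\tfrac34)=\varkappa'(-\tfrac34).
\]

The function $1+\partial_\xi^2W$ vanishes on the intervals $[-a(t),a(t)]$ and $H_l(t)$, which will be the holes, and it lies between two positive constants elsewhere. On either side of $\{t=-3/4\}$ the function $W$ is $C^{1,1}$. By the last condition on $a$, the jump of $\partial_tW$ across this line vanishes for $|\xi|\ge1/4$. For $|\xi|\le1/4$ the jump is convex in $\xi$, because $\xi^2/2+W$ is constant in $\xi$ below the line and convex above it. Hence the jump is non-positive.

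Let $\mathcal W:=b^{-2n}W(\xi,t)$ on the blocks of every cell of level $j$, where $n=n_0+2j$, and $\mathcal W:=0$ elsewhere. By the conditions on $a_l$ at $t_l$ and on $a$ at $-1$, the pieces match to first order along the bottom of each child. We define
\[
\phi:=\phi_0+\mathcal W\,\partial_p^2\phi_0 .
\]

\step{Step 5: $\phi$ satisfies the assumptions of Step 1.}
Consider a block of a cell of level $j$. It lies over an interval $I$ of generation $n'\in\{n,n+2\}$, and its distance from $Z\cap(I\times\R)$ is at least $b^{-j-1}/2>2b^{-n'}$. Therefore
\[
j\le n(z)\le n'-1\qquad\text{on the block.}
\]
Terms of generation less than $n'$ are quadratic in $p\in I$. So $A:=-\partial_p^2\phi_0$ is, on the block, a smooth function of $q$ alone. If $Q\ni z$ is the square of generation $n(z)$, then
\[
A=w\Big(1-(1-1/b)\,\chi\big((q-q_Q)/w\big)\Big),\qquad w=b^{-n(z)} .
\]
We have $\partial_p^2\phi=-A(1+\partial_\xi^2W)$ and, away from the line $\{t=-3/4\}$,
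\[
\partial_q^2\phi=\partial_q^2\phi_0-A''\mathcal W-2A'\partial_q\mathcal W-A\,\partial_q^2\mathcal W .
\]
By convexity of $\xi^2/2+W$ and of $\xi^2/2+V$ we have $|\mathcal W|\le2b^{-2n'}$. Thus $|A''\mathcal W|\le Cb^{-2}w$ with an absolute constant, while $\partial_q^2\phi_0\ge w/2$ wherever $A''\ne0$. The last two terms are bounded by $Cb^{2j-2n}=Cb^{-n_0-n}$, with $C$ independent of $n_0$, while $\partial_q^2\phi_0\ge b^{-n-2}$ by \eqref{base}. Choosing first $M$ and then $n_0$ large, we obtain
\[
\tfrac12\partial_q^2\phi_0\le\partial_q^2\phi\le2\,\partial_q^2\phi_0 .
\]
The jumps of $\partial_q\phi$ are non-negative and occur only on holes. Almost every vertical or horizontal line misses $Z$ and meets finitely many blocks, and $\phi$ is continuous. Hence $\phi$ is convex in $q$, and concave and uniformly $C^{1,1}$ in $p$.

The holes shrink as $q$ increases. Together with $Z$ and the bottom side of $S$, they therefore fill a set $\{-1\le q\le k(p)\}$, where $k<1$ is continuous. All the assumptions of Step 1 hold with $\mathcal D:=\{|p|<1,\ k(p)<q<1\}$, and
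\[
\Lambda=\{|y_1|<1,\ \rho(y_1)<y_2<1\},\qquad\rho(p):=\partial_q^+\phi(p,k(p))<1 .
\]

\step{Step 6: the boundary and the singular set.}
Constants may now depend on $n_0$ as well. The formulas of Step 5 and \eqref{base} give $|\partial_q^2\phi|+|\partial_p\partial_q\phi|\le Cb^{-j}$ a.e. in each cell of level $j$. Two points $z,z'$ of the graph of $k$ in such a cell can be joined by two vertical segments in $\mathcal D$ and a horizontal segment at a generic height slightly above both. This yields
\[
|\rho(p)-\rho(p')|\le Cb^{-j}|z-z'| .
\]
Call {\em base} of a cell the interval of the $p$-axis given by $|\xi|\le1/2$. Over the base, the graph of $k$ stays in the cell. So the oscillation of $\rho$ on a base of level $j$ is at most $Cb^{-2j}$, which is a fixed multiple of its length. Removing from this base the bases of the children, we are left with finitely many intervals. On each of them $k$ is $Cb^{j}$-Lipschitz, because the endpoints of the holes move with non-zero speed, and hence $\rho$ is $C$-Lipschitz. Outside the base of level $0$ we have $k=-1$, and $\rho$ is Lipschitz there too. Adding up, we get
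\[
|\rho(p)-\rho(p')|\le C|p-p'|+Cb^{-2j}\qquad\text{for all }p,p'\text{ and all }j .
\]
Thus $\Lambda$ is a Lipschitz domain.

Finally, every cell contains holes, so $\mathsf X(Z)\subset\Sigma$. If $(p,q)\in Z$, then $|\mathcal W(p',q)|\le C|p'-p|^2$, so $\mathsf X=\mathsf X_0$ on $Z$. The points of $Z$ are coded by sequences of digits $(i_j,i_j')$, which we choose independently and uniformly at random. By \eqref{sep}, the condition that $\mathsf X(z)$ belong to a given disc of radius $cb^{-4N}$ determines $q$ up to generation $4N$ and $p$ up to generation $2N$. It therefore determines $i_j'$ for $j\le4N$ and $i_j$ for $j\le N-n_0$, and its probability is at most $CM^{-5N}$. We conclude that
\[
\dim_H\Sigma\ge\frac54\,\frac{\log M}{\log b},
\]
which tends to $5/4$ as $M\to\infty$.
\end{proof}

\begin{proof}[Proof of the Lemma]
Let $F'$ be a compact set of diameter at most $h$ such that $\mathcal A:=\Gamma\cap(B\times F')$ is not empty. Choose $(x^\pm,y^\pm)\in\mathcal A$ such that $L:=|x^+-x^-|$ is the diameter of $\pi(\mathcal A)$. After subtracting an affine function from $u$, we may assume that $y^-=0$ and $u\ge u(x^-)=0$. For $(x,y)\in\mathcal A$ we then have
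\[
0\le u(x)\le y\cdot(x-x^-)\le hL .
\]
By \eqref{tri}, the triangle with vertices $x^-,x^+,x$ has area at most $C_0hL$. Since $[x^-,x^+]$ is a diameter, $\pi(\mathcal A)$ lies within distance $2C_0h$ of this segment. With $F'=\overline B_h(y)$, and $2h$ in place of $h$, this proves (c).

Now cover $F$ by $Ch^{-s}$ sets $F'$. For each of them, the points of $\mathcal A$ whose projection is within distance $\ell$ of $x^-$ or $x^+$ are covered by $C\ell/h$ balls of radius $h$ in $\R^4$. The total measure of all these points is at most $Ch^{D-s-\kappa}$, which is summable over dyadic $h$. So, for $\mu$-a.e. $\gamma=(x,y)$ and all small dyadic $h$, the point $\gamma$ belongs to a set $\mathcal A$ with $|x^\pm-x|\ge\ell$. This is (a).

For such $\gamma$ and $h$, let $(x',y')\in\Gamma\cap B_{c\ell}(\gamma)$. If $c$ and $h/\ell=h^\kappa$ are small, then $x'$ lies in the double of $B$, its orthogonal projection on the line through $x^\pm$ belongs to $[x^-,x^+]$, and $|y'|\le h+c\ell\le L/(4C_0)$. Let $r$ be the distance of $x'$ from this line. By convexity, $u(x')\le hL+|y'|r$. Applying \eqref{tri} to the triangle with vertices $x^-,x^+,x'$, we get
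\[
\tfrac12Lr\le C_0hL+\tfrac14Lr ,
\]
that is, $r\le4C_0h$. Hence $\pi(\Gamma\cap B_{c\ell}(\gamma))$ is contained in a rectangle with sides $2c\ell$ and $8C_0h$, and (b) follows.
\end{proof}

\end{document}
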